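\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand\frg{\mathfrak{g}}
\newcommand\frk{\mathfrak{k}}
\newcommand\mh{\mathcal{H}}
\newcommand\mb{\mathcal{B}}
\newcommand\ml{\mathcal{L}}
\newcommand\mr{\mathcal{R}}
\newcommand\V{\mathbb{V}}
\newcommand\E{\mathbb{E}}
\newcommand\bv{\mathbf{v}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\re{\operatorname{Re}}
\newcommand\cf[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[An $L^2$ metric for the KZ/Hitchin connection]{Unitarity of the KZ/Hitchin connection for an $L^2$ metric on theta functions in arbitrary genus}
\author{Claude}
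\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple Lie algebra, level and genus, we show that the KZ/Hitchin connection projectively preserves an $L^2$ metric on generalized theta functions. The metric comes from a positive, absolutely continuous measure on the moduli stack of parabolic bundles. A Gibbs property determines the image of this measure under the theta map up to scale. It follows that the connection is projectively the Chern connection of the $L^2$ metric attached to a smooth Hermitian metric on the theta line bundle. In genus $0$ our metric is also of geometric origin in the sense of Ramadas and Belkale.
\end{abstract}
\maketitle

\section{Introduction}
Let $\frg$ be a simple complex Lie algebra with simply connected group $G$, let $k\geq1$ be an integer, and let $\lambda_1,\dots,\lambda_N$ be dominant weights of level $k$. A smooth pointed curve $(C;P_1,\dots,P_N)$ of genus $g$ then has a space of conformal blocks $\V$, which we assume to be non-zero. These spaces carry a flat projective connection \cite{TUY}.

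One has $\V=H^0(\mb,\ml)$, where $\mb$ is the stack of $G$-bundles on $C$ with Borel reductions at the $P_i$ and $\ml$ is the theta line bundle \cite{LS}. In this description the connection is that of Hitchin and Axelrod--Della Pietra--Witten \cite{H,ADW}; see \cite{La,BMW,AH}.

Geometric quantization suggests that the invariant metric on $\V$ should be an integral of $|s|^2$ over the moduli of bundles. Gaw\c{e}dzki and his collaborators started from such an expression, with a formal functional integral as the weight. They transformed it heuristically into integrals over configurations of points on the curve \cite{FGK,Ga,FG}. In genus $0$, Ramadas \cite{R} (for $\mathfrak{sl}_2$) and Belkale \cite{B} (for all $\frg$) proved that the transformed integrals converge and give a flat metric, induced from a Gauss--Manin system. Later developments are in \cite{BM,BF}. Unitarity in all genera is known through tensor categories \cite{Ki,W}, and the corresponding positivity for unitary strongly rational vertex operator algebras is proved in \cite{OA}. The functional integral for $\mathrm{SL}_2$ is constructed in \cite{GKR}.

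We return to the original expectation of an integral over the moduli of bundles. This is a stronger property than unitarity. For example, a relation $s_1s_2=s_3^2$ between theta functions forces $\|s_3\|^2\leq\|s_1\|\|s_2\|$ for an $L^2$ metric, but not for an arbitrary metric on $\V$.

By a \emph{measure} on $\mb$ we mean a positive measure with values in $|\ml|^{-2}$, so that $|s|^2$ can be integrated. Null sets and absolute continuity refer to Lebesgue measure in smooth charts. Roughly, a measure is \emph{Gibbs} if, for every choice of discs about the $P_i$, it arises from unitary flat bundles outside the discs by clutching with a certain universal random loop (Definition \ref{gibbs}).

\begin{theorem}\label{main}
Let $\frg$, $k$, $g$ and the weights be arbitrary.
\begin{enumerate}
\item There is an absolutely continuous Gibbs measure $\mu$ on $\mb$. All theta functions are square integrable for it.
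\item Any two Gibbs measures have proportional images under the theta map $\mb\dashrightarrow\mathbb{P}(\V^*)$. In particular, the metric
$$H(s)=\int_{\mb}|s|^2\,d\mu$$
is canonical up to a positive factor.
\item The KZ/Hitchin connection preserves $H$ projectively.
\end{enumerate}
\end{theorem}

When theta functions separate general bundles, (2) says that the absolutely continuous Gibbs measure itself is unique up to scale.

\begin{theorem}\label{smooth}
Let a complex manifold $S$ parametrize smooth pointed curves. Let $M\to S$ be a relative moduli space of regularly stable parabolic bundles, with non-empty fibers and a smooth fiberwise volume form. There is a smooth Hermitian metric on $\ml$ over $M$ for which theta functions are square integrable and the KZ/Hitchin connection is projectively the Chern connection of the $L^2$ metric.
\end{theorem}

This includes Hitchin's setting of bundles without parabolic structure, with the Liouville volume form. In genus $0$ we obtain the following strengthening of \cite[Theorem 1.1]{B}.

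\begin{corollary}\label{zero}
Over the configuration space of points on $\mathbb{A}^1$, the bundle of conformal blocks has a flat metric which is both of geometric origin and the $L^2$ metric of a Gibbs measure.
\end{corollary}

The proofs of Theorems \ref{main} and \ref{smooth} do not assume that the connection is unitary. We do not prove that the density of $\mu$ is smooth, and the metric on $\ml$ in Theorem \ref{smooth} involves choices. We make no assertion about Gauss--Manin systems when $g>0$.

\subsection{The main steps}
We first construct a random point on the orbit of the highest weight vector whose covariance is the identity. Invariant measures of this kind are due to Pickrell \cite{Pi}, and Baverez \cite{Bav} has given a probabilistic construction in the vacuum case. We give a direct construction for all weights.

A subsurface $\Sigma\subset C$, obtained by removing discs, and a unitary flat bundle on $\Sigma$ then determine a measure on $\mb$. The role of flat bundles is suggested by \cite[Section 8.11]{PS} and \cite{Do}. The main point is that these measures satisfy a heat equation on a \emph{compact} group as $\Sigma$ varies. It is Bernard's equation \cite{Be} for the double of $\Sigma$.

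The maximum principle shows that the convex hull of these measures decreases as $\Sigma$ shrinks. Two theorems on conformal embeddings \cite{FB,KPT} allow us to compare all choices of $\Sigma$. Finally, Harnack's inequality shows that the convex hulls shrink to a point.

\section{Conformal blocks and analytic loops}
We assume $N\geq1$ and $2g-2+N>0$. In the other cases one adds points of weight $0$, which changes neither $\V$ nor its connection, and pushes the measure forward. By Theorem \ref{main}(3), the metric is independent of their position.

\subsection{Notation}
Normalize the invariant form by $(\theta,\theta)=2$. Let $g^*$ be the dual Coxeter number, $\kappa=k+g^*$, and $\varrho$ the half sum of the positive roots. Let $K\subset G$ be the compact form, $x\mapsto x^*$ the antilinear map equal to $-1$ on $\frk$, and $\{x_a\}$ an orthonormal basis of $i\frk$.

On the unitary integrable module $\mh_\lambda$, with highest weight vector $v_\lambda$, the commutator of two loops is $[X,Y]+k\Res(dX,Y)$. Here $\Res=\frac1{2\pi i}\oint_{|w|=1}$. We write $x(m)=x\otimes w^m$, and $L_m$ for the Sugawara operators. For $\xi=\sum\xi_mw^{m+1}\partial_w$ put $T(\xi)=\sum\xi_mL_m$, so that $[T(\xi),X]=-\xi X$.

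Set $\mh=\bigotimes\mh_{\lambda_i}$ and $v=\bigotimes v_{\lambda_i}$. Loops and vector fields acting on $\mh$ have $N$ components, and $\Res$ is summed over them.

A \emph{core} of $C$ is the closure $\Sigma$ of the complement of disjoint closed discs $D_i$ about the $P_i$ with real analytic boundaries. As coordinates we use Riemann maps $w_i:D_i\to\{|w|\leq1\}$ with $w_i(P_i)=0$. Let $\Psi:\mh\to\V^*$ be the projection to the coinvariants. All families below are real analytic.

\subsection{Convergence}\label{conv}
For a linear map $\Psi'$ from $\mh$ to a finite dimensional space, with components $\Psi'_m$ in degree $m$, put $\|\Psi'\|_R^2=\sum R^{2m}\|\Psi'_m\|^2$. Call $\Psi'$ \emph{analytic} if this is finite for some $R>1$.

The series that sews conformal blocks along coordinate discs of radii $R,R'$ converges absolutely for sewing parameters of modulus less than $RR'$, locally uniformly in holomorphic families \cite{Gui}. Apply this to $C$ and its mirror image. It follows that $\Psi$ is analytic, and that it varies analytically in families for some norm $\|\cdot\|_R$.

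We also use the standard integration of the loop algebra \cite{GW}. The norm of $x(m)$ in degree $d$ is $O(\sqrt{(1+|m|)(1+d)})$. For an analytic loop $X$ and $1<R'<R$ close to $1$, this gives
$$\|\Psi'X\|_{R'}\leq c\,(R-R')^{-1/2}\|\Psi'\|_R .$$
Hence $\Psi'e^X$ converges. Analytic loops in $G$ act projectively on analytic maps, smoothly in families, and loops in $K$ act unitarily.

\begin{lemma}\label{value}
Let $\gamma$ be an analytic loop, and let $E(\gamma)\in\mb$ be obtained by gluing trivial bundles on $\Sigma$ and on the discs by $\gamma$. Then $\Psi\gamma(v)\in\V^*$ is evaluation of theta functions on a non-zero vector of $\ml^{-1}_{E(\gamma)}$. If $\gamma$ extends holomorphically to $\Sigma$, then $\Psi\gamma$ is a multiple of $\Psi$.
\end{lemma}
\begin{proof}
By Runge's theorem, $\Psi X=0$ for every $X$ holomorphic near $\Sigma$. The group of $G$-valued maps holomorphic near $\Sigma$ is connected by the Oka principle, so it is generated by exponentials. This proves the second assertion.

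The first assertion holds for meromorphic loops by the construction of the isomorphism in \cite{LS}. In general $E(\gamma)$ is algebraic and trivial away from the $P_i$. Thus $\gamma$ is a product of a map holomorphic on $\Sigma$, a loop meromorphic on the discs, and an element of the Iwahori subgroup.
\end{proof}

\subsection{The connection}\label{conn}
A holomorphic family of curves is trivial near any proper compact subset of a fiber, since such a subset has a Stein neighborhood. Consequently the members $\Sigma_s\subset C_s$ of a family of cores embed, locally in $s$, in a fixed open surface. Let $\xi$ be the velocity of their parametrized boundaries. In a trivialization of $\V$ which is parallel for the KZ/Hitchin connection, we have by definition \cite{TUY}
\begin{equation}\label{tuy}
\partial_s\Psi=\Psi\,(T(\xi)+\text{a scalar}).
\end{equation}
If the pointed curve is fixed, we take $\xi$ holomorphic on the discs and zero at their centers. Then \eqref{tuy} is the rule for a change of coordinates.

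\section{A random loop}
Fix a weight $\lambda$ of level $k$. Let $\widehat N\subset G(\mathbb{C}[[w^{-1}]])$ be the pro-unipotent group of the negative affine roots. Choose root vectors $f_\beta$ of weight $-\beta$ which form a basis of its Lie algebra, orthonormal for $\frac1{2\pi}\int_0^{2\pi}(X,Y^*)$. Here $\beta=\alpha+m\delta$ runs over the positive affine roots with multiplicity.

Let $B_t$ be a standard Brownian motion on $\mathfrak{h}_{\mathbb{R}}$. Let $Z_\beta$ be complex Brownian motions with standard real and imaginary parts. All of these are independent. Put
$$\beta(t)=(\alpha,B_t)+2t\bigl((\lambda+\varrho,\alpha)+m\kappa\bigr),$$
and solve
\begin{equation}\label{sde}
dn_t=\sqrt2\;n_t\sum_\beta e^{-\beta(t)}f_\beta\,dZ_\beta(t),\qquad n_0=1.
\end{equation}
There are no It\^o corrections in holomorphic coordinates. In each finite dimensional quotient of $\widehat N$, the solution is a finite sum of iterated integrals. Since $\beta(t)/t$ has a positive limit, these converge almost surely as $t\to\infty$. Set $n=n_\infty$ and $\bv=nv_\lambda$. The latter is a vector in the completion of $\mh_\lambda$ by degree.

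Let $\mathrm{SU}(2)_i\subset\mathrm{SL}(2)_i$ be the subgroups attached to a simple affine root $\alpha_i$.

\begin{proposition}\label{inv}
Let $\eta\in\mathrm{SU}(2)_i$. Almost surely $\eta n=n'b$, with $n'\in\widehat N$ and $b$ upper triangular in $\mathrm{SL}(2)_i$. For measurable $f\geq0$,
$$\E\bigl[\|bv_\lambda\|^2f(n')\bigr]=\E f(n).$$
\end{proposition}
\begin{proof}
Let $F_i$ be the Chevalley generator, $l\geq0$ the value of the affine highest weight on $\alpha_i^\vee$, and $\sigma^2=(\alpha_i,\alpha_i)$. Write $n_t=u_te^{\zeta_tF_i}$, where $u_t$ lies in the subgroup whose Lie algebra $\mathfrak{u}$ is spanned by the remaining $f_\beta$. Put $y_t=e^{-\alpha_i(t)}$.

Regard $(\zeta_t,y_t)$ as a point of the upper half space $\mathrm{SL}(2)/\mathrm{SU}(2)$. It is the coset of $a_t=e^{\zeta_tF_i}e^{\alpha_i(t)\alpha_i^\vee/2}$, and it is a diffusion with generator
$$\tfrac{\sigma^2}2\bigl(y^2\Delta_\zeta+(y\partial_y)^2-2(l+1)y\partial_y\bigr).$$
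This is the Doob transform of hyperbolic Brownian motion by $y^{-l}$.

Let $P_{\zeta'}=y/(y^2+|\zeta-\zeta'|^2)$. The functions $y^{-l}$ and $P_{\zeta'}^{l+2}$ have the same eigenvalue for the hyperbolic Laplacian. Hence $\frac{l+1}{\pi}y^lP_{\zeta'}^{l+2}$ is harmonic for our diffusion. It has integral $1$ in $\zeta'$ and is an approximate identity as $y\to0$, so it is the exit density. In particular $\zeta_\infty$ has density $\frac{l+1}\pi(1+|\zeta|^2)^{-l-2}$. Conditioned on $\zeta_\infty=\zeta'$, the path is the Doob transform of hyperbolic Brownian motion by $P_{\zeta'}^{l+2}$. These conditional laws are $\mathrm{SU}(2)$-equivariant. Therefore the law of the path, weighted by $(1+|\zeta_\infty|^2)^l$, is $\mathrm{SU}(2)$-invariant.

The process $\beta^\perp(t)=\beta(t)-\frac12\langle\beta,\alpha_i^\vee\rangle\alpha_i(t)$ is independent of this path, and is constant along $\alpha_i$-strings. Equation \eqref{sde} gives
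$$du_t=\sqrt2\;u_t\Ad(a_t)\sum_{\beta\neq\alpha_i}e^{-\beta^\perp(t)}f_\beta\,dZ_\beta .$$
The last sum is an $\mathrm{SU}(2)$-invariant noise on $\mathfrak{u}$. So the conditional law of $u_\infty$ depends only on the cosets $a_t\mathrm{SU}(2)$, and it does so equivariantly.

Thus the law of $(u_\infty,\zeta_\infty)$, weighted by $(1+|\zeta_\infty|^2)^l$, is invariant under $(u,\zeta)\mapsto(\eta u\eta^{-1},\eta\zeta)$. This map is $n\mapsto n'$, and $\|bv_\lambda\|^2=(1+|\zeta|^2)^l/(1+|\eta\zeta|^2)^l$.
\end{proof}

From now on $n$ has $N$ independent components, of weights $\lambda_1,\dots,\lambda_N$, and $\bv=nv$.

\begin{corollary}\label{isom}
The map $\psi\mapsto\psi(\bv)$ extends to an isometry from the Hilbert dual of $\mh$ to square integrable random variables. Almost surely $n$ converges for $|w|>1$.
\end{corollary}
\begin{proof}
The functionals of finite degree with $\E|\psi(\bv)|^2<\infty$ form a subspace stable under every $\mathrm{SU}(2)_i$, and this second moment is an invariant form on it. The subspace contains $v^*$, since $v^*(\bv)=1$. The first assertion follows by irreducibility.

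For the second, consider one component. Moving $n$ past a loop $X$ gives
$$v^*(X\bv)=\Res(X,j)\,dw,\qquad j=w^{-1}n\lambda n^{-1}-k\,\frac{dn}{dw}\,n^{-1}.$$
The coefficients of $j$ have second moments of polynomial growth, so $j$ converges almost surely for $|w|>1$. In a faithful representation, $n$ is a formal solution of the linear equation $k\,dn/dw=w^{-1}n\lambda-jn$. This equation has a regular singular point at $\infty$, so $n$ converges for $|w|>1$.
\end{proof}

The graded dimensions of $\mh$ grow subexponentially. Hence, for an analytic loop $\gamma$, the series $\Psi\gamma(\bv)$ converges absolutely almost surely. We apply Lemma \ref{value} to slightly larger discs. It shows that $\gamma n$ defines a random bundle $E(\gamma n)$, and that $\Psi\gamma(\bv)$ is evaluation on a vector of $\ml^{-1}$ at this bundle. We denote that vector by $\gamma\bv$.

\begin{proposition}\label{ac}
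The law of $E(\gamma n)$ is absolutely continuous. In particular, $\Psi\gamma(\bv)\neq0$ almost surely.
\end{proposition}
\begin{proof}
Fix $n$. We claim that the deformations $E(\gamma e^{tX}n)$, with $X$ a polynomial loop in $\frk$, span the tangent space of $\mb$ over $\mathbb{R}$.

Otherwise there is a non-zero Higgs field $\omega$ with nilpotent residues such that $\re\Res(\omega,X)=0$ for all such $X$. Near $\partial D_i$, write $\omega=\sum\omega_mw^m\,dw/w$ in the frame between $\gamma$ and $n$. The condition says that $\omega_{-m}=\omega_m^*$. The coefficient of $(dw/w)^2$ in $(\omega,\omega)$ is then $\sum(\omega_m,\omega_m^*)$. It vanishes because the residue is nilpotent. So $\omega=0$, which proves the claim.

The polynomial loops in $\frk$ are spanned by a sequence $X_1,X_2,\dots$ of conjugates of elements of the $\mathfrak{su}(2)_i$ under the group generated by the $\mathrm{SU}(2)_i$. Put $\eta(t)=e^{t_1X_1}\cdots e^{t_pX_p}$, and let $Z\subset\mb$ be null. By Fubini's theorem, the pairs $(t,n)$ such that $E(\gamma\eta(t)n)$ lies in $Z$ and is submersive in $t$ form a null set.

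By Proposition \ref{inv} we may substitute $\eta(t)^{-1}n$ for $n$. The resulting null set contains $(t,n)$ for all small $t$ whenever $E(\gamma n)\in Z$ and $X_1,\dots,X_p$ span the tangent space there. This event therefore has probability zero. Now let $p\to\infty$.
\end{proof}

\section{Formulation of the uniqueness theorem}
A \emph{test function} is a real function $\varphi$ on $\V^*$, smooth away from $0$, with $\varphi(cx)=|c|^2\varphi(x)$. It defines a section of $|\ml|^2$. Hermitian forms are test functions, and we fix a positive definite one, $\varphi_0$. For an analytic map $\Psi':\mh\to\V^*$ put
$$\Phi(\Psi')=\E\,\varphi(\Psi'(\bv)).$$

By Corollary \ref{isom}, $\Phi$ is continuous in the Hilbert norm. By Proposition \ref{inv} it is invariant under the $\mathrm{SU}(2)_i$. These generate a dense subgroup of the loop group of $K$ \cite[Chapters 3 and 5]{PS}, so $\Phi$ is invariant under all analytic loops in $K$.

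The function $\Phi$ is $C^2$ along families of maps $\Psi\gamma$, and it can be differentiated twice under the expectation. Indeed, $d\varphi$ is Lipschitz, and the second derivatives of $\varphi$ are bounded and continuous away from $0$. So Corollary \ref{isom}, Proposition \ref{ac} and dominated convergence apply.

Let
$$\mr=\operatorname{Hom}(\pi_1(C-\{P_i\}),K)\cong K^r,\qquad r=2g+N-1.$$
Given a core $\Sigma$ and $\rho\in\mr$, choose a holomorphic trivialization of the flat bundle near $\Sigma$, and an analytic unitary frame along $\partial\Sigma$. On the universal cover $\widetilde\Sigma$, these are maps $h:\widetilde\Sigma\to G$ and $e:\partial\widetilde\Sigma\to K$ with
$$h(\delta u)=h(u)\rho(\delta)^{-1},\qquad e(\delta u)=\rho(\delta)e(u).$$
Locally they can be chosen to depend analytically on $\rho$. Their product $\gamma=he$ is an analytic loop. Put
$$\Psi_\rho=\Psi\gamma,\qquad F^\varphi(\rho)=\Phi(\Psi_\rho),\qquad R^\varphi_\Sigma=F^\varphi/F^{\varphi_0}.$$

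The map $\Psi_\rho$ is defined only up to a scalar. By Lemma \ref{value} and the invariance of $\Phi$, the ratio $R_\Sigma^\varphi$ is a well defined $C^2$ function on $\mr$. Let $I_\Sigma(\varphi)$ be its range, a compact interval.

Choose $h$ and $e$ measurably in $\rho$. For a section $f$ of $|\ml|^2$, viewed as a function on $\ml^{-1}$, set
$$\mu_{\Sigma,\rho}(f)=\E f(\gamma\bv)/F^{\varphi_0}(\rho).$$
This is an absolutely continuous measure on $\mb$, and $\mu_{\Sigma,\rho}(\varphi)=R^\varphi_\Sigma(\rho)$.

\begin{definition}\label{gibbs}
A measure $\mu$ on $\mb$ is Gibbs if for every core $\Sigma$ there is a finite non-zero positive measure $\sigma$ on $\mr$ such that $\mu(\varphi)=\int\mu_{\Sigma,\rho}(\varphi)\,d\sigma(\rho)$ for all test functions $\varphi$.
\end{definition}

This notion does not depend on $\varphi_0$. Theorem \ref{main} will be deduced from the following result.

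\begin{theorem}\label{unique}
As $\Sigma$ runs over all cores of $C$, the intervals $I_\Sigma(\varphi)$ have exactly one common point $\ell(\varphi)$, and $\ell$ is linear. The same holds if $\Sigma$ runs only over the cores contained in a given one.
\end{theorem}

\section{Correlation functions on the double}
Let $\widehat\Sigma=\Sigma\cup\overline\Sigma$ be the double of $\Sigma$. The flat bundle extends to it by reflection. Fix $\varphi$ and write $F=F^\varphi$.

\subsection{Ward identities}
The frame $e$ identifies loops with sections of the adjoint bundle along $\partial\Sigma$. In this frame the flat connection is $\nabla=d+\ad A$, where $A=e^{-1}de$. Put
$$\pi(X)=X-k\Res(A,X).$$
Then $\pi(X)^*=\pi(X^*)$ and $[\pi(X),\pi(Y)]=\pi([X,Y])+k\Res(\nabla X,Y)$.

On sections holomorphic on $\Sigma$ this cocycle vanishes. Such sections form a perfect Lie algebra acting on $\Psi_\rho$ by scalars. Therefore $\Psi_\rho\pi(X)=0$ for them.

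Let $\partial_X$ be the holomorphic derivative at $t=0$ along $\Psi'\mapsto\Psi'e^{t\pi(X)}$. Define
$$\cf{X}=\partial_X\Phi(\Psi_\rho),\qquad\cf{XY}=\partial_X\partial_Y\Phi(\Psi_\rho).$$
The conjugate operator $\bar\partial_X$ commutes with $\partial_Y$, and the invariance of $\Phi$ says that $\bar\partial_X\Phi=\partial_{X^*}\Phi$. We obtain the following rules.
\begin{enumerate}
\item[(W1)] $\cf{XY}-\cf{YX}=\cf{[X,Y]}+k\Res(\nabla X,Y)F$.
\item[(W2)] $\overline{\cf X}=\cf{X^*}$ and $\overline{\cf{XY}}=\cf{Y^*X^*}$. The real derivatives of $\Phi$ and $\cf Y$ along $\pi(X)$ are $\cf{X+X^*}$ and $\cf{XY}+\cf{YX^*}$.
\item[(W3)] If $X$ extends holomorphically to $\Sigma$, then $\cf X=\cf{XY}=0$. If $Y$ extends holomorphically to $\overline\Sigma$, then $\cf Y=\cf{XY}=0$.
\end{enumerate}

\begin{lemma}\label{ope}
The distribution kernels of $\cf X$ and $\cf{XY}$ extend to forms on $\widehat\Sigma$ and $\widehat\Sigma^2$ with values in the adjoint bundles. In a flat frame, write them as $\cf{J_x(u)}$ and $\cf{J_x(u)J_y(w)}$, with $x,y\in\frg$. The first is holomorphic. The second is symmetric, and its only pole is
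\begin{equation}\label{pole}
\frac{k(x,y)F}{(u-w)^2}+\frac{\cf{J_{[x,y]}(w)}}{u-w}.
\end{equation}
\end{lemma}
\begin{proof}
By (W3) and Serre duality, the first kernel is a boundary value from both sides of $\partial\Sigma$. So it is holomorphic.

The second kernel is a boundary value from $\Sigma\times\overline\Sigma$, and its transpose is one from $\overline\Sigma\times\Sigma$. By (W1) they agree once \eqref{pole} is subtracted. The edge of the wedge theorem gives the extension near $\partial\Sigma\times\partial\Sigma$. Rule (W3) continues it in either variable to all of $\widehat\Sigma$. What remains is a compact subset of the Stein surface $(\widehat\Sigma-\partial\Sigma)^2$, and Hartogs' theorem applies.
\end{proof}

In a local coordinate put
$$\cf{T(w)}=\frac1{2\kappa}\lim_{u\to w}\Bigl(\sum_a\cf{J_{x_a}(u)J_{x_a}(w)}-\frac{k\dim\frg\cdot F}{(u-w)^2}\Bigr).$$
This transforms as a quadratic differential, up to $F$ times a fixed multiple of the Schwarzian derivative. In the coordinates of a projective structure it is a holomorphic quadratic differential on $\widehat\Sigma$.

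\subsection{Variation of the flat bundle and of the core}
Let $\rho$ vary with a parameter $t$. Put $\phi=h^{-1}\partial_th$ and $\psi=(\partial_te)e^{-1}$. Then $\phi$ is holomorphic and $\psi$ is $\frk$-valued. With $c=(\partial_t\rho)\rho^{-1}$,
\begin{equation}\label{cocycle}
\psi(\delta u)-\Ad\rho(\delta)\psi(u)=c(\delta)=\Ad\rho(\delta)\phi(u)-\phi(\delta u).
\end{equation}
For some scalar $\vartheta_t$ we have
\begin{equation}\label{vart}
\partial_t\Psi_\rho=\Psi_\rho(\pi(X)+\vartheta_t),\qquad X=\gamma^{-1}\partial_t\gamma=\Ad(e^{-1})(\phi+\psi).
\end{equation}

Next let the core vary as in Section \ref{conn}. Keep $h$ fixed on the ambient open surface, and keep $e$ fixed as a function of the $w_i$. Then $\gamma^{-1}\partial_s\gamma=\gamma^{-1}\xi\gamma-A(\xi)$. So \eqref{tuy} becomes
\begin{equation}\label{vars}
\partial_s\Psi_\rho=\Psi_\rho(T_A(\xi)+\vartheta_s),
\end{equation}
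where $\vartheta_s$ is a scalar and
$$T_A(\xi)=T(\xi)-A(\xi)+\tfrac k2\Res(A,A(\xi)).$$
The one-form $\vartheta$ does not depend on $\varphi$. We write $D=d-2\re\vartheta$.

\begin{proposition}\label{heat}
Suppose that the pointed curve is fixed, or that $\varphi$ is Hermitian. Then
\begin{equation}\label{heateq}
D_sF=2\re\Res\,\xi\cf{T}.
\end{equation}
The right side is the pairing of $\cf T$ with the Kodaira--Spencer class of the family $\widehat\Sigma_s$, up to a term $c(s)F$ with $c(s)$ independent of $\varphi$ and $\rho$.
\end{proposition}
\begin{proof}
Put $z=\Psi_\rho(\bv)$, and let $\varphi',\varphi''$ denote the holomorphic derivatives of $\varphi$ at $z$. Then
\begin{equation}\label{chain}
\cf{XY}=\E\,\varphi'\bigl(\Psi_\rho\pi(X)\pi(Y)\bv\bigr)+\E\,\varphi''\bigl(\Psi_\rho\pi(X)\bv,\Psi_\rho\pi(Y)\bv\bigr).
\end{equation}

We first show that the second term does not contribute to $\Res\xi\cf T$. For Hermitian $\varphi$ it is zero. Otherwise the curve is fixed, so $\xi_m=0$ for $m<0$.

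The coset Virasoro operators \cite{GKO} on $\mh_\lambda\otimes\mh_\lambda$ commute with the diagonal loop algebra. Those of positive index kill $v_\lambda\otimes v_\lambda$, and that of index $0$ multiplies it by a scalar. The same therefore holds for $\bv\otimes\bv$. Written out, this says that for $m\geq0$
$$\sum_{a,j}x_a(m-j)\bv\otimes x_a(j)\bv\equiv k\,(L_m\bv\otimes\bv+\bv\otimes L_m\bv)\pmod{\mathbb{C}\,\bv\otimes\bv}.$$
We may apply $\Psi_\rho\otimes\Psi_\rho$ and take expectations termwise. This is because $\|\Psi_\rho x(j)\|$ decays exponentially as $j\to-\infty$ and grows at most polynomially as $j\to\infty$. Euler's identity gives $\varphi''(z,\cdot)=0$. Hence the contribution vanishes, and so do those of the scalars $\pi(X)-X$.

The first term of \eqref{chain} involves ordinary products of operators. Let $J(u)$ be the usual current, so that $X=\Res(X,J)\,du$. The current in a flat frame is $\Ad e(u)(J(u)-kA(u))$. With $\epsilon=u-w$,
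$$\Ad(e(u)^{-1}e(w))=1-\epsilon\ad A+\tfrac{\epsilon^2}2\bigl((\ad A)^2-\ad A'\bigr)+\cdots.$$
Insert this in the operator product expansion of $J$. The regularized square of the flat current is
$$:\!(J-kA,J-kA)\!:-\,2g^*(A,J)+kg^*(A,A)=2\kappa\bigl(T-(A,J)+\tfrac k2(A,A)\bigr).$$
So $\Res\xi\cf T=\E\,\varphi'(\Psi_\rho T_A(\xi)\bv)$, and \eqref{vars} gives \eqref{heateq}.

Finally, let $\bar\xi$ be the reflection of $\xi$ in $\partial\Sigma$. By (W2), the right side of \eqref{heateq} is $\Res(\xi-\bar\xi)\cf T$. The vector field $\xi-\bar\xi$ along $\partial\Sigma$ represents the Kodaira--Spencer class of the double. Passing to a projective structure produces the term $c(s)F$.
\end{proof}

\section{Proof of Theorem \ref{unique}: ``When the discs move''}
We mark a core by its homotopy equivalence with $C^\circ=C-\{P_i\}$.

\begin{proposition}\label{couch}
The function $R_\Sigma^\varphi$ depends only on the marked conformal type of $\Sigma$, and not on its position in $C$.
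\end{proposition}
\begin{proof}
Two homotopic conformal embeddings between Riemann surfaces of finite topology are isotopic through conformal embeddings \cite{FB}. Apply this to two embeddings in $C^\circ$ of a small neighborhood of $\Sigma$.

After shrinking the neighborhood, we may take the isotopy piecewise real analytic. Indeed, nearby embeddings can be joined using the local flow of a nowhere vanishing holomorphic vector field on $C^\circ$.

Along the isotopy the double is constant. By Proposition \ref{heat}, all the $F^\varphi$ are multiplied by a common factor.
\end{proof}

\begin{proposition}\label{max}
If a core $\Sigma'$ lies in the interior of $\Sigma$, then $I_{\Sigma'}(\varphi)\subset I_\Sigma(\varphi)$.
\end{proposition}
\begin{proof}
Uniformize the annuli between the two boundaries. Their concentric circles give a family $\Sigma_s$ from $\Sigma$ to $\Sigma'$, with $\re(\xi(w)/w)>0$ on $|w|=1$. Since $\mr$ is compact, it suffices to show that $\partial_sR^\varphi\geq0$ at each point where $R^\varphi$ attains its minimum. The maximum is treated by changing the sign of $\varphi$.

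Subtracting a multiple of $\varphi_0$, we may assume that $F\geq0$ and $F(\rho)=0$.

Every analytic loop $X$ occurs in \eqref{vart}. To see this, solve the Dirichlet problem on $\Sigma$ in the flat adjoint bundle with boundary value $X+X^*$. On $\widetilde\Sigma$ the solution is $\phi+\phi^*$ with $\phi$ holomorphic. Then $\psi=\Ad(e)X-\phi$ is $\frk$-valued, and \eqref{cocycle} holds for a $\frk$-valued cocycle $c$. Since $\pi_1(\Sigma)$ is free, $c$ is tangent to $\mr$. The freedom in $h$ and $e$ realizes every solution $(\phi,\psi)$ of \eqref{cocycle}.

Along each of these paths, $\Phi$ has the minimum value $0$ at $\Psi_\rho$. Hence $\cf X=0$ for all $X$. The second derivative along a path then depends only on its tangent $X$. For $X=X^*$ it equals $4\cf{XX}$, which is therefore non-negative.

The pole \eqref{pole} is now absent, so we may let $X$ tend to $x_a$ times a delta function. This gives $w^2\cf{T(w)}\geq0$ on $|w|=1$. By \eqref{heateq}, $\partial_sF(\rho)\geq0$.
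\end{proof}

\section{Proof of Theorem \ref{unique}: ``When the core becomes thin''}
Choose distinct real points $a_1,b_1,\dots,a_r,b_r$. Remove from the closed upper half plane (including $\infty$) the half discs of radius $\sqrt q$ about them. Glue the resulting arcs by
$$\delta_j(u)=a_j-\frac{q}{u-b_j}.$$
For a suitable ordering of the points, the result $\Sigma_q$ has the topological type of a core, and we fix a marking. The double $\widehat\Sigma_q$ is obtained from $\mathbb{P}^1$ by the same gluing. We identify $\mr$ with $K^r$ by $\rho_j=\rho(\delta_j)$.

\begin{lemma}\label{embed}
For every core $\Sigma$ and all sufficiently small $q$, the marked surface $\Sigma_q$ is isomorphic to a core in the interior of $\Sigma$.
\end{lemma}
\begin{proof}
By \cite{KPT}, a topological embedding of Riemann surfaces, with image not contained in a disc or a punctured disc, is homotopic to a conformal embedding if it does not increase the extremal length of any simple multicurve.

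Consider a multicurve which crosses the $r$ handles $p$ times in total, in minimal position and counted with weights. Its extremal length in the fixed surface $\Sigma$ is $O(p^2)$, as one sees by drawing parallel bands. Each handle of $\Sigma_q$ contains a strip of width $\pi$ and length $|\log q|+O(1)$. The Euclidean metric on these strips bounds the extremal length in $\Sigma_q$ below by $c\,p^2|\log q|$, with $c>0$ fixed. The same bound holds, with a smaller constant, in a small neighborhood of $\Sigma_q$ in its double. Apply the criterion to this neighborhood.
\end{proof}

By Section \ref{conn}, these embeddings in $C$ can be chosen locally to depend analytically on $q$. By Proposition \ref{couch}, the choice does not affect $R^\varphi_{\Sigma_q}$.

\subsection{Periods}
For $x\in\frk$, let $D_{j,x}$ be the derivative $D$ along $\rho_j\mapsto e^{tx}\rho_j$. Extend this linearly to $x\in\frg$. Let $\Res_{a_j}$ be $\frac1{2\pi i}$ times the integral over $|u-a_j|=\sqrt q$.

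\begin{lemma}\label{periods}
For $w$ outside the $2r$ circles,
$$\Res_{a_j}\cf{J_x(u)}=D_{j,x}F,\qquad\Res_{a_j}\cf{J_x(u)J_y(w)}=D_{j,x}\cf{J_y(w)}.$$
\end{lemma}
\begin{proof}
By \eqref{vart} and (W2), $D_tF=\cf{\phi+\phi^*}$, where $\phi^*$ extends holomorphically to the lower half plane. Apply Cauchy's theorem to $(\phi,\cf J)$ on the upper half of the fundamental domain, and to $(\phi^*,\cf J)$ on the lower half. By \eqref{cocycle}, the integrals over the paired arcs combine to $\sum_j\Res_{a_j}(c(\delta_j),\cf J)$. This proves the first formula.

For the second, it suffices to take $w$ real. The correlation functions do not depend on the unitary frame, so we may choose $e$ such that $\psi$ vanishes to second order at $w$. Then $e(w)$ and $A(w)$ are stationary, and (W2) gives
$$D_t\cf{J_y(w)}=\cf{XJ_y(w)}+\cf{J_y(w)X^*}.$$
These two terms are integrals in $u$, passing above and below $w$ respectively. The parts containing $\psi$ cancel, since they have no pole at $w$. The rest is computed as before.
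\end{proof}

\begin{lemma}\label{normal}
The scalar factor in $\Psi_\rho$ can be chosen so that $\re\vartheta=0$ on the product of $\mr$ with an interval of values of $q$.
\end{lemma}
\begin{proof}
The operator $D$ is unaffected by a change of $h$ or $e$. So it is a connection on the real line bundle in which $F$ takes its values. Since $\mr$ is simply connected, it suffices to prove that $D$ is flat.

By Lemma \ref{periods}, $D_{j,x}D_{j',y}F$ is a double contour integral. Interchanging the contours and using \eqref{pole} gives
$$[D_{j,x},D_{j',y}]F=-\delta_{jj'}D_{j,[x,y]}F .$$
The underlying vector fields satisfy the same relations, and $F^{\varphi_0}>0$. Hence $D$ is flat along $\mr$.

For the mixed direction, the definitions give
$$[T_A(\xi),\pi(X)]=-\pi(\nabla_\xi X),\qquad\partial_tT_A(\xi)=-\pi(\partial_tA(\xi)).$$
Also $\partial_sX=\Ad(e^{-1})\xi\phi$ and $\partial_tA=\Ad(e^{-1})d\psi$, so $\partial_sX+\partial_tA(\xi)=\nabla_\xi X$. The compatibility of \eqref{vart} and \eqref{vars} thus reduces to $\partial_s\vartheta_t=\partial_t\vartheta_s$.
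\end{proof}

\subsection{A uniformly parabolic equation}
\begin{proposition}\label{parab}
Put $\tau=-\log q$. For large $\tau$, with a normalization independent of $\varphi$, the functions $F^\varphi$ satisfy
\begin{equation}\label{pde}
\partial_\tau F=\frac1{2\kappa}\Delta F+Q_\tau F .
\end{equation}
Here $\Delta$ is the Laplacian of $K^r$, and $Q_\tau$ is a real differential operator of order at most $2$. It is independent of $\varphi$, and its coefficients are smooth and $O(q)$.
\end{proposition}
\begin{proof}
Let $p$ run over the $2r$ points $a_j,b_j$. Fix $\epsilon>0$ such that the discs of radius $3\epsilon$ about them are disjoint.

Let $\omega$ be a one-form on $\widehat\Sigma_q$ with values in the adjoint bundle. We allow it a pole of order at most $2$, with principal part $\omega^w$, at a point $w$ on one of the circles $|w-p|=2\epsilon$. Let $\sum_m\omega_{p,m}(u-p)^{-m-1}du$ be its Laurent series about $p$. Cauchy's formula and the gluing give
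\begin{gather*}
\omega=\omega^w+\sum_p\sum_{m\geq0}\frac{\omega_{p,m}\,du}{(u-p)^{m+1}},\\
\omega_{a_j,m}=-(-q)^m\Ad(\rho_j)\,\omega_{b_j,-m}\qquad(m\in\mathbb{Z}).
\end{gather*}

For $m\geq1$, the coefficient $\omega_{p,-m}$ is a Taylor coefficient of the sum of the other principal parts. So the $\omega_{p,m}$ with $m\geq1$ satisfy a linear system whose data are $\omega^w$ and the periods $\omega_{a_j,0}$. In the norm $\sum\epsilon^{-m}|\omega_{p,m}|$, this system has the form $y=O(q)y+O(q)(\text{data})$. A Neumann series solves it. The solution is $O(q)$ times the data, with the same bound for the derivatives of its coefficients in $\rho$.

Apply this first to $\cf{J_y(w)}$, and then to $\cf{J_x(u)J_y(w)}$ as a form in $u$. The data are given by \eqref{pole} and Lemma \ref{periods}, with $D=d$ by Lemma \ref{normal}. On the circles $|w-p|=2\epsilon$ we get
$$2\kappa\cf{T(w)}=\sum_a\Bigl(\sum_p\frac{V_{p,x_a}}{w-p}\Bigr)^2F+O(q),$$
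where $V_{a_j,x}=D_{j,x}$ and $V_{b_j,x}=-D_{j,\Ad(\rho_j)x}$. The error is an operator of order at most $2$, with coefficients $O(q)$, applied to $F$.

The Kodaira--Spencer class of $q\partial_q$ is represented by $(w-a_j)\partial_w$ on the circles about the $a_j$. Use Proposition \ref{heat}, and absorb $c(s)$ in the normalization. This gives
$$q\partial_qF=\sum_j\Res_{a_j}(w-a_j)\cf{T(w)}=\frac1{2\kappa}\sum_{j,a}D_{j,x_a}^2F+O(q).$$
Since $x_a\in i\frk$, the double sum is $-\Delta F$. Taking real parts gives \eqref{pde}.

By Proposition \ref{couch} and its proof, the solutions for different local choices of embedding differ by constant factors. They therefore patch together.
\end{proof}

\subsection{End of the proof}
For large $\tau$, equation \eqref{pde} is uniformly parabolic with bounded coefficients on the compact manifold $K^r$. The Harnack inequality \cite{KS} and the maximum principle give a constant $c\geq1$, independent of $\tau$, with the following property. Every non-negative solution on $[\tau,\tau+2]$ satisfies $\max F\leq c\min F$ at time $\tau+2$.

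Let $[m,M]$ and $[m',M']$ be the ranges of $R^\varphi$ at times $\tau$ and $\tau+2$. By the maximum principle, the first contains the second. Apply Harnack's inequality to $F^\varphi-mF^{\varphi_0}$ and to $F^{\varphi_0}$. We get $M'-m\leq c^2(m'-m)$, and hence
$$M'-m'\leq(1-c^{-2})(M-m).$$
Thus $R^\varphi_{\Sigma_q}$ converges uniformly to a constant $\ell(\varphi)$ as $q\to0$, and $\ell$ is linear.

By Lemma \ref{embed} and Propositions \ref{couch} and \ref{max}, every interval $I_\Sigma(\varphi)$ contains $I_{\Sigma_q}(\varphi)$ for small $q$. So it contains $\ell(\varphi)$. The cores $\Sigma_q$ can be placed inside any given core, and the lengths of their intervals tend to $0$. This proves Theorem \ref{unique}.

\section{Unitarity}
\subsection{Proof of Theorem \ref{main}}
Fix a core $\Sigma$. The functions $R^\varphi_\Sigma$ form a subspace of $C(\mr)$ containing the constants, and $\ell(\varphi)\leq\max R^\varphi_\Sigma$. By the theorems of Hahn--Banach and Riesz, there is a probability measure $\sigma_\Sigma$ on $\mr$ with
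$$\ell(\varphi)=\int R^\varphi_\Sigma\,d\sigma_\Sigma .$$
Put $\mu=\int\mu_{\Sigma,\rho}\,d\sigma_\Sigma(\rho)$. It is absolutely continuous by Proposition \ref{ac}, and $\mu(\varphi)=\ell(\varphi)$. The displayed formula holds for every core, so $\mu$ is Gibbs. Since $\mu(\varphi_0)=1$, theta functions are square integrable. This proves (1).

Let $\mu'$ be any Gibbs measure. The ratio $\mu'(\varphi)/\mu'(\varphi_0)$ lies in every $I_\Sigma(\varphi)$, so it equals $\ell(\varphi)$. Test functions determine the image of a measure in $\mathbb{P}(\V^*)$, which proves (2). The form $H$ is positive definite, because the zeros of a non-zero theta function form a null set.

For (3), consider a family of pointed curves $C_s$ and a core $\Sigma\subset C_0$. By Section \ref{conn}, the same surface $\Sigma$ is a core of $C_s$ for small $s$. So is every core $\Sigma'\subset\Sigma$. Trivialize $\V$ by parallel transport, and let $\varphi$ be Hermitian.

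The double of $\Sigma'$ does not vary with $s$. By Proposition \ref{heat}, the interval $I_{\Sigma'}(\varphi)$ is therefore independent of $s$. By Theorem \ref{unique}, so is $\ell(\varphi)$. Taking for $\varphi$ the squared modulus of an element of $\V$, we see that $H$ is constant in this trivialization. This proves (3).

\subsection{Proof of Theorem \ref{smooth}}
The center of $G$ acts trivially on $\ml$ because $\V\neq0$, so $\ml$ descends to $M$. Normalize $H$ smoothly over $S$, and fix $s_0\in S$. Let $\mathcal{K}$ be the convex cone of Hermitian forms on $\V$ generated by the squared moduli of evaluation at points of $M_{s_0}$.

A non-zero element of the dual cone is a Hermitian test function $\varphi\neq0$ which is non-negative on $M_{s_0}$. By polarization, it does not vanish identically on $\mb$. It is real analytic, $\mb$ is irreducible, and the complement of the regularly stable locus is null. Hence $\varphi>0$ almost everywhere, and $\mu(\varphi)>0$. It follows that $H$ lies in the \emph{interior} of $\mathcal{K}$.

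So $H$ is a combination, with positive coefficients, of finitely many evaluation forms which span the space of Hermitian forms. Replace each evaluation by a smooth compactly supported density with values in $|\ml|^{-2}$, concentrated near its point and defined for $s$ near $s_0$. Call the resulting forms $H_j(s)$.

Choose also an everywhere positive smooth density whose form $H_0(s)$ is finite and smooth in $s$. A locally finite sum of bump functions with sufficiently small coefficients will do. For small $\epsilon>0$ and $s$ near $s_0$, we then have
$$H(s)=\epsilon H_0(s)+\sum_jc_j(s)H_j(s)$$
with smooth positive functions $c_j$.

A partition of unity on $S$ gives an everywhere positive smooth density on $M$ which represents $H$. Dividing it by the given volume form yields a Hermitian metric on $\ml$. The KZ/Hitchin connection is holomorphic and preserves $H$ projectively, so it is projectively the Chern connection of $H$.

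\subsection{Proof of Corollary \ref{zero}}
By \cite{B}, over a dense Zariski open set, there is a flat embedding $\iota$ of $\V$ into the Gauss--Manin system of a smooth projective family. Its image consists of holomorphic forms of top degree, and the Hodge form pulls back to a flat metric $H'$.

Write $H=H'(P\,\cdot,\cdot)$, and scale $\mu$ so that $\det P=1$. By Theorem \ref{main}(3), the positive operator $P$ is flat. Then $\iota\circ P^{1/2}$ is a flat embedding with the same image, and it pulls the Hodge form back to $H$. When the monodromy is irreducible, $P=1$, and $H$ is exactly the metric of \cite{B}.

\end{document}
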